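\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\renewcommand\P{{\mathbf{P}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\C{{\mathbf{C}}}
\newcommand\I{{\mathbf{I}}}
\newcommand\m{{\mathbf{m}}}
\newcommand\K{{\mathcal{K}}}
\newcommand\EE{{\mathcal{E}}}
\newcommand\A{{\mathcal{A}}}
\newcommand\eps{\varepsilon}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[A criterion for the circular law]{Random matrices: a necessary and sufficient condition for the circular law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N_n$ be a matrix of order $n$ whose entries are iid copies of a complex random variable $x_n$, and let $\mu_n$ be the empirical distribution of its eigenvalues. Assume only that $n\E\log^2(1+|x_n|)$ is bounded.

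We prove that $\mu_n$ tends to the circular law in probability if and only if the length of a centered row tends to $1$ in probability. More generally, $\mu_n$ has a limit whenever this length converges in distribution. No density is needed, and the entries may be arbitrarily sparse or have infinite variance. Under a mild further assumption the convergence is almost sure.

The main tool is a bound for the small singular values of $M+N_n-z$, averaged over $z$. It allows a general deterministic matrix $M$, even when $N_n$ is discrete and has only $\kappa n$ non-zero entries for a small constant $\kappa$.
\end{abstract}

\maketitle

\section{Introduction}

Let $x=x_n$ be a complex random variable whose law may depend on $n$, and let $N_n=(x_{ij})$ be the matrix of order $n$ with iid entries distributed as $x$. Any normalization is included in $x$. The \emph{empirical spectral distribution} (ESD) of $N_n$ is $\mu_n:=\frac1n\sum_k\delta_{\lambda_k}$, where the $\lambda_k$ are its eigenvalues. Let $\mu_\infty$ be the uniform distribution on the unit disk. The \emph{weak} and \emph{strong circular laws} assert that $\mu_n\to\mu_\infty$ weakly, in probability and almost surely respectively. This paper concerns the following question.

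\vskip2mm
{\it For which laws $x_n$ does $\mu_n$ converge, and when is the limit $\mu_\infty$?}
\vskip2mm

The classical case is $x=\xi/\sqrt n$, where $\xi$ is fixed with mean zero and variance one. Mehta \cite{Me} treated complex Gaussian $\xi$. Following Girko \cite{Gi}, Bai \cite{Bai} treated variables with a bounded density and enough moments. The density assumption was removed in \cite{GT,PZ,TV1}; in particular Tao and Vu \cite{TV1} proved the strong law when $\E|\xi|^{2+\eta}<\infty$. They later showed that finite variance is enough \cite{TV2}.

In the sparse case each entry is kept with probability $\rho$, and $x=\I_\rho\xi/\sqrt{n\rho}$. After \cite{GT,TV1,Wo,BR}, the weak law was proved for all $n\rho\to\infty$ by Rudelson and Tikhomirov \cite{RT} for real $\xi$, and by Sah, Sahasrabudhe and Sawhney \cite{SSS1} for complex $\xi$. Basak and Rudelson \cite{BR} obtained the strong law for sub-Gaussian $\xi$ and $n\rho\ge\exp(c\sqrt{\log n})$. For $0/1$ entries of mean $d/n$, the existence of a limit is the main theorem of \cite{SSS2}. He and Huang \cite{HH} recently settled the analogous problem for regular digraphs.

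For infinite variance, the results we know of require smoothness. Bordenave, Caputo and Chafa\"{\i} \cite{BCC} found the limit for stable tails. Heiny and Louvaris \cite{HL} proved a circular law for self-normalized matrices in the domain of attraction of the normal law. Both papers assume a bounded density. The work of Han and Song \cite{HS} on general variance profiles also excludes atoms.\footnote{The preprint \cite{BH} states the strong law for independent entries of unit variance under Lindeberg's condition. Its third step treats the small singular values of $N_n-z$ as distances from $z$ to nearby eigenvalues. We cannot justify this for non-normal matrices, and we do not rely on that paper.}

We answer the question under the single assumption
\begin{equation}\label{H}
\sup_n\ n\,\E\log^2(1+|x_n|)<\infty,
\end{equation}
which is much weaker than the boundedness of $n\E|x_n|^2$. Put
$$a_n:=\E x\I(|x|\le1),\qquad S_n:=\sum_{j=1}^n|x_{1j}-a_n|^2 .$$

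\begin{theorem}[Criterion for the circular law]\label{crit}
Assume \eqref{H}. The weak circular law holds if and only if $S_n\to1$ in probability.
\end{theorem}

\begin{theorem}[Limit law]\label{limit}
Assume \eqref{H}, and suppose that $S_n$ converges in distribution to $S$. Then $\mu_n$ converges in probability to a deterministic, rotation invariant probability measure $\mu_S$, which depends only on the law of $S$.
\end{theorem}

Under \eqref{H} the sequence $S_n$ is tight, so Theorem \ref{limit} describes every subsequential limit of $\mu_n$. Its Hermitian counterpart is due to Jung \cite{Ju}. From now on $x'$ denotes an independent copy of $x$.

\begin{theorem}[Strong convergence]\label{strong}
In Theorem \ref{limit}, suppose that $S$ is not identically zero and that, for some constant $C$,
$$\P(|x|>n^C)\le n^{-4},\qquad \frac{n\,\P(|x-x'|\ge n^{-C})}{\log^3n}\to\infty .$$
Then $\mu_n\to\mu_S$ almost surely, however the matrices $N_n$ are coupled.
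\end{theorem}

These theorems contain the circular laws of \cite{TV1,TV2,RT,SSS1} and the limit theorem of \cite{SSS2}. They also give the following results, in which $\xi$ is fixed and may be discrete.

\begin{itemize}
\item If $\xi$ is non-constant and $\E|\xi|^2\I(|\xi|\le t)$ is slowly varying, then the strong circular law holds for $x=\xi/b_n$, with the usual normalizing constants $b_n$.
\item If $\P(|\xi|>t)$ is regularly varying of index $-\alpha\in(-2,0)$, then the ESD for $x=\xi/b_n$ converges almost surely. Thus the convergence theorem of \cite{BCC} needs no density.
\item If $\E\log^2(1+|\xi|)<\infty$, then the ESD of the weighted sparse digraph $x=\I_{d/n}\xi$ converges in probability.
\item The strong sparse circular law holds for $n\rho/\log^3n\to\infty$, assuming only finite variance.
\end{itemize}

\begin{remark}
We do not know whether \eqref{H} can be dropped from Theorem \ref{crit}, or whether the extra assumptions in Theorem \ref{strong} are needed. Our proof also uses the fact that the random entries are identically distributed.
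\end{remark}

The main ingredient is Theorem \ref{ssv}, which says that the small singular values of $M+N_n-z$ contribute little to its log-determinant. It takes the place of the least singular value bound in \cite{TV1}. We state it in Section \ref{s2}, develop the tools in Sections \ref{s3}--\ref{s6}, and prove it in Section \ref{s7}. Section \ref{s8} deduces Theorem \ref{limit} and the sufficiency in Theorem \ref{crit}. Necessity is proved in Section \ref{s9}, and Theorem \ref{strong} in Section \ref{s10}.

\begin{definition}[Notation]
We take $n$ large throughout. Both $X\ll Y$ and $X=O(Y)$ mean $|X|\le CY$. In Sections \ref{s2}--\ref{s7} the constant depends only on the parameters $C_0,\kappa,R$ of Theorem \ref{ssv}. We write $\I(E)$ for an indicator, $\I_\rho$ for a $0/1$ variable of mean $\rho$, and $D$ for the disk $\{|z|\le R\}$. A matrix $X$ has rows $X_i$ and singular values $s_i(X)$, and $X_B$ is the submatrix formed by the rows in $B$. For a row vector $c$ and a subspace $V\subset\C^n$, let $\|c\|_V:=\sup\{|cv|:v\in V,\ |v|\le1\}$.
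\end{definition}

\section{Small singular value bound}\label{s2}

Let $M$ be a deterministic matrix of order $n$, put $X=M+N_n$, and define
$$U_{n,\eta}(z):=\frac1{2n}\log\det\big((X-z)(X-z)^*+\eta^2\big),\qquad U_n:=U_{n,0}.$$
The ESD of $X$ is $\frac1{2\pi}\Delta U_n$. For fixed $\eta>0$ the function $U_{n,\eta}$ is accessible by Hermitian methods, so the issue is to let $\eta$ tend to $0$.

\begin{theorem}[Small singular value bound]\label{ssv}
For any $C_0,\kappa,R,\eps>0$ there are $\eta>0$ and $n_0$ with the following property. If $n\ge n_0$ and
\begin{equation}\label{hyp}
\begin{gathered}
\frac1n\sum_i\log^2(e+|M_i|^2)\le C_0,\qquad n\E\log^2(1+|x|)\le C_0,\\
n\E\min(1,|x-x'|^2)\ge\kappa,
\end{gathered}
\end{equation}
then $\E\int_D(U_{n,\eta}-U_n)\,dz\le\eps$.
\end{theorem}

\begin{corollary}[Convergence to the Brown measure]\label{brown}
Suppose that \eqref{hyp} holds for $M=M_n$ with fixed $C_0,\kappa$. Suppose also that for every $z$ the expected singular value distribution of $M_n+N_n-z$ converges weakly to some $\sigma_z$, and put $U(z):=\int\log s\,d\sigma_z(s)$. Then $\E\|U_n-U\|_{L^1(D)}\to0$ for every $R$. The ESD of $M_n+N_n$ converges in probability to a probability measure $\mu$, and $\int\log|z-w|\,d\mu(w)=U(z)$ for almost every $z$.
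\end{corollary}

For regularization by dense Gaussian noise see \cite{Sn,GWZ}. The noise allowed here is as sparse as possible. Indeed, take $x=\I_{\kappa_n/n}$ with $\kappa_n\to0$, and let $M_n$ be a direct sum of nilpotent Jordan blocks of size $L_n\to\infty$, where $\kappa_nL_n\to0$. Most blocks are untouched, so the ESD tends to $\delta_0$. But $U=\log^+|z|$ is the potential of the unit circle.

Here is the plan of the proof. As in \cite{TV2}, we build the determinant from distances of rows to subspaces. We delete a small random set of rows, strip the noise from a somewhat larger set, and then restore both gradually. If a restored row is very close to the span of the others, then the kernel of the others must be spread out (Section \ref{s3}). In that case adding noise to a stripped row increases the volume, and this gain pays for the loss (Section \ref{s6}). Lifting small singular values by random local changes is also central to \cite{SSS1,SSS2,HH}. From \cite{SSS1,SSS2} we take the idea of saving rows with unusually many entries for last.

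We first record some elementary facts. For a square matrix $X$ put
$$Y:=X-z,\qquad \K=\K(X):=\Big(\frac1n\sum_i\log^2(e+s_i(X)^2)\Big)^{1/2}.$$
By concavity and Schur's majorization theorem, $\K^2\le\frac1n\sum_i\log^2(e+|X_i|^2)$. A row $w$ of $N_n$ satisfies $\log(e+|w|^2)\le1+\sum_j\log(1+|w_j|^2)$, so \eqref{hyp} gives
\begin{equation}\label{mom}
\E\log^2(e+|w|^2)\ll1,\qquad \E\K(M+N_n)^2\ll1 .
\end{equation}
For $|z|\le R+3$, interlacing and Cauchy--Schwarz give
\begin{equation}\label{rows}
\log\det(I+Y_BY_B^*)\ll\K\sqrt{n\,\#B}.
\end{equation}
Let $Z(z):=\sum_i\log^+(1/s_i(Y))=\sum_i\log^+s_i(Y)-\sum_k\log|\lambda_k(X)-z|$. Since $\log|z|$ is locally square integrable (a fact used similarly in \cite{TV1}),
\begin{equation}\label{Z}
\|Z\|_{L^2(|z|\le R+3)}\ll\K n .
\end{equation}

For $T\subset[n]$, let $V_T$ be the common kernel of the rows of $Y$ outside $T$. For $t\in T$, the quantity $\|Y_t\|_{V_T}$ is the distance from $Y_t$ to the span of those rows.

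\begin{lemma}[Small distances give small singular values]\label{dim}
Let $Y$ be invertible, and let $T_1,S$ be disjoint subsets of $T$ with $\|Y_t\|_{V_T}\le e^{-\lambda}$ for all $t\in S$. Then there is a subspace $W\subset V_T$ of dimension at least $\#T_1+\#S/2$ on which $|Y_{T_1^c}v|\le e^{1-\lambda}|v|$. In particular, $Y_{T_1^c}$ has at least $\#S/2$ singular values not exceeding $e^{1-\lambda}$.
\end{lemma}

\begin{proof}
The space $V_{T_1\cup S}\subset V_T$ has dimension $\#T_1+\#S$. The restriction of $Y_{T_1^c}$ to it has squared Hilbert--Schmidt norm at most $e^{-2\lambda}\#S$. So this restriction has at most $\#S/2$ singular values above $e^{1-\lambda}$.
\end{proof}

\section{Sparse near-eigenvectors}\label{s3}

Suppose that $Y$ nearly annihilates many vectors supported on a fixed set $B$. Then the principal minor $\det Y_{BB}$ is very small. This minor is a monic polynomial in $z$ of degree $\#B$, so it cannot be very small for many $z$. We need the same conclusion when $B$ varies with $z$.

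\begin{definition}
Let $k_{\lambda,\beta}(X;z)$ be the largest dimension of a subspace $W$ such that $|Yv|\le e^{-\lambda}|v|$ on $W$, and $\|e_j\|_W\le e^{-\lambda}$ for all but at most $\beta n$ indices $j$.
\end{definition}

\begin{theorem}[Sparse near-eigenvectors are rare]\label{uc}
For any matrix $X$, any $\lambda\ge3$ and any $0<\beta\le1$,
$$\int_Dk_{\lambda,\beta}(X;z)\,dz\ll n\Big(\frac{\K\beta^{1/3}}\lambda+e^{-\lambda}\Big).$$
\end{theorem}

We pass to a fixed set $B$ by harmonic extension, a device suggested by Kiselman's minimum principle \cite{Ki}.

\begin{proof}
For $\tau\in[0,1]^n$ put
$$F(z,\tau):=\log\det\big(Y^*Y+\operatorname{diag}(e^{-\lambda(1+\tau_j)})\big),$$
and let $F_0(z):=F(z,0)$ and $G(z):=\max_{\#B\le\beta n}\big(F_0(z)-F(z,1_B)\big)\ge0$. Write $\Pi_B$ for the coordinate projection onto $B$.

Take $W$ as in the definition, of dimension $k$, and let $B$ be its exceptional set of indices. The form $|\Pi_{B^c}v|^2$ has trace at most $ne^{-2\lambda}$ on $W$. Hence it is at most $e^{-\lambda}|v|^2$ on a subspace of dimension at least $k-ne^{-\lambda}$. On that subspace the matrix defining $F(z,1_B)$ is at most $3e^{-2\lambda}$. The matrix defining $F_0$ dominates it and is at least $e^{-\lambda}$. Therefore $G\ge\frac\lambda2(k-ne^{-\lambda})$. With $r:=\beta^{1/3}$, it suffices to prove
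\begin{equation}\label{G}
\int_DG\ll\K rn .
\end{equation}

Fix $|z_0|\le R+2$, and let $\A_r$ denote the mean over the circle $|z-z_0|=r$. Choose a maximizing set $B(\zeta)$ measurably on this circle. Let $\tau_j(z)$ be the Poisson integral of $\I(j\in B(\zeta))$. Each $e^{-\lambda(1+\tau_j(z))}$ is the squared modulus of a holomorphic function. By the Cauchy--Binet formula, $F(z,\tau(z))$ is therefore subharmonic. It is bounded and has radial limits $F_0-G$ almost everywhere, so
$$\A_{r/2}F(z,\tau(z))\le\A_r(F_0-G).$$

Since $\sum_j\tau_j(z_0)\le\beta n$, the set $B:=\{j:\tau_j(z_0)>r\}$ has at most $r^2n$ elements. By Harnack's inequality, $\tau_j(z)\le3r$ for $j\notin B$ and $|z-z_0|=r/2$. On this circle we thus have
$$F(z,\tau(z))\ge\log\det(Y^*Y+\delta\Pi_{B^c}),\qquad\delta:=e^{-\lambda(1+3r)}.$$
The ratio $\det(Q+\delta\Pi_B)/\det Q$ decreases as the positive matrix $Q$ increases, and $Y^*Y+\delta\Pi_{B^c}\ge\delta(Y_B^*Y_B+\Pi_{B^c})$. Hence
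$$\log\frac{\det(Y^*Y+\delta)}{\det(Y^*Y+\delta\Pi_{B^c})}\le\log\det(I+Y_BY_B^*)-2\log|\det Y_{BB}|.$$
As $\det Y_{BB}$ is monic up to sign, $\A_{r/2}\log|\det Y_{BB}|\ge\#B\log(r/2)$. By \eqref{rows}, the right side above has mean at most $O(\K rn)$.

Next, $u\mapsto\log\det(Y^*Y+e^{-u})$ is convex. This gives
$$F_0-\log\det(Y^*Y+\delta)\le3r\big(\log\det(Y^*Y+1)-F_0\big)\ll r(Z+n).$$
Combining these estimates, we obtain
$$\A_rG\le(\A_r-\A_{r/2})F_0+O\big(r\A_{r/2}Z+\K rn\big).$$
Integrate in $z_0$ against a Lipschitz cutoff $\chi\ge0$ that equals $1$ for $|z_0|\le R+1$ and vanishes for $|z_0|\ge R+2$. The left side is at least $\int_DG$. The first term on the right becomes $\int F_0\,(\A_r-\A_{r/2})\chi$, and $(\A_r-\A_{r/2})\chi=O(r)$. Since $|F_0|\ll Z+\K n$, the bound \eqref{G} follows from \eqref{Z}.
\end{proof}

\section{Deleting random rows}\label{s4}

A left near-null vector that is spread out is unlikely to survive the deletion of a random set of rows. The next lemma makes this precise.

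\begin{lemma}[Random deletion]\label{del}
Fix $X$, and let $T$ contain each index independently with probability $\theta>0$. For $\lambda\ge6$,
$$\E\int_D\#\{i:s_i(Y_{T^c})\le e^{-\lambda}\}\,dz\ll\K^2\,\frac n\lambda\,(\theta\lambda)^{-1/4}.$$
\end{lemma}

\begin{proof}
Fix $z$ with $Y$ invertible, and let $m:=\#\{i:s_i(Y)\le e^{1-\lambda/2}\}\ll Z/\lambda$. Let $W$ be spanned by the left singular vectors being counted, extended by zero on $T$, so that $|u^{\mathsf T}Y|\le e^{-\lambda}|u|$ on $W$. Then $\dim W\le m$. By \eqref{Z}, this settles the case $\theta\lambda\le1$.

Otherwise put $\beta:=(\theta\lambda)^{-3/4}$. Let $d_j$ be the distance from $Y_j$ to the span of the rows outside $T\cup\{j\}$, and let $B:=\{j:d_j\le e^{-\lambda/2}\}$. The variable $d_j$ is independent of the event $j\in T$. By Lemma \ref{dim},
$$\theta\,\E\#B=\E\#(B\cap T)\le2m .$$
For $u\in W$ and $j\notin B$ we have $|u_j|\le|u^{\mathsf T}Y|/d_j\le e^{-\lambda/2}|u|$. So $\dim W\le k_{\lambda/2,\beta}(X^{\mathsf T};z)$ whenever $\#B\le\beta n$. By Markov's inequality,
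$$\E\dim W\le k_{\lambda/2,\beta}(X^{\mathsf T};z)+\frac{2m^2}{\theta\beta n}.$$
Now integrate, using Theorem \ref{uc} and \eqref{Z}.
\end{proof}

From here to the end of Section \ref{s7} we assume \eqref{hyp}, with $\kappa\le1$. Let $\m$ be the law of a row of $N_n$, and write $\EE f:=\E\int_Df\,dz$.

\begin{definition}[States and test rows]
A \emph{state} is a measure $\nu\le2\m+\delta_0$ on $\C^n$ of total mass $1-\theta$, where $0\le\theta\le1/2$. Put $\theta^+:=\theta+1/n$. The state defines a random matrix $Y_\nu$ with independent rows. Row $i$ is \emph{absent} with probability $\theta$. Otherwise it is $M_i+w_i-ze_i$, where the \emph{noise} $w_i$ is distributed according to $\nu$. A row with zero noise is \emph{bare}. For $0\le\eta\le1$ let
$$\Psi_\eta(\nu):=\frac1{2n}\EE\log\det(Y_\nu Y_\nu^*+\eta^2).$$
A \emph{test law} is a probability measure $\nu'$ with $\theta^+\nu'\le2\m+\delta_0$. To form a \emph{test row}, choose $t\in[n]$ uniformly, sample the other rows from $\nu$, and give row $t$ noise of law $\nu'$. Let $V$ be the kernel of the other present rows, and put $d:=\|Y_t\|_V$.
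\end{definition}

Theorem \ref{ssv} asks us to compare $\Psi_0(\m)$ with $\Psi_\eta(\m)$. All these quantities are finite, by \eqref{mom} and \eqref{Z}. Put
$$\ell_L(d):=\min\big(L,\log^+(1/d)\big).$$
Inserting the test row multiplies the determinant by a factor $d_\eta^2$. Here $d_0=d$ and $\max(d,\eta)\le d_\eta\le|Y_t|+\eta$, as one sees by appending the columns $\eta I$. Since $\Psi_\eta(\nu+s\nu')$ is a polynomial in $s$, differentiation row by row gives
\begin{equation}\label{der}
\frac{d}{ds}\Psi_\eta(\nu+s\nu')=\EE\log d_\eta\ge-\EE\,\ell_{\log(1/\eta)}(d),
\end{equation}
where the right side is evaluated in the state $\nu+s\nu'$. The upper bound on $d_\eta$, with \eqref{mom} and Cauchy--Schwarz, shows that deleting rows costs little:
\begin{equation}\label{remove}
\Psi_\eta(\nu)\ge\Psi_\eta(\tilde\nu)-O(\sqrt h)\quad\text{if $\nu\le\tilde\nu$ are states whose masses differ by $h$.}
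\end{equation}

Let $q_\beta=q_\beta(V)\in[0,1]$ be the $\lceil\beta n\rceil$-th largest of the numbers $\|e_j\|_V$. It measures how well the kernel is spread.

\begin{lemma}[Estimates for a test row]\label{test}
For any state and test law the following hold.
\begin{itemize}
\item[(i)] $\EE\log^+(1/d)\ll1/\theta$.
\item[(ii)] If $L\ge12$, then
$$\theta\,\EE\big(\log(1/d)-L\big)_+\ll(\theta L)^{-1/4},\qquad\Psi_{e^{-L}}(\nu)-\Psi_0(\nu)\ll(\theta L)^{-1/4}.$$
\item[(iii)] If $\beta\le1/4$, $\theta^+\le\beta^2$ and $L\le\beta^{-9}/\theta^+$, then
$$\EE\min\big(\ell_L(d),\log(1/q_\beta)\big)\ll\beta^{1/4}/\theta^+ .$$
\end{itemize}
\end{lemma}

\begin{proof}
Sample all rows from $\nu$, let $T$ be the absent set, and fill it in with independent noise of law $\nu'$. The resulting square matrix has $\E\K^2\ll1$. For any event concerning $(V,Y_t)$, the expected number of $t\in T$ for which it holds is $\theta n$ times its probability for a test row.

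(i) By Lemma \ref{dim}, $\theta n\P(d\le e^{-\lambda})\le2\E\#\{i:s_i(Y)\le e^{1-\lambda}\}$. Integrate over $\lambda\ge0$ and use \eqref{Z}.

(ii) Split $T$ into $T_1$ and $T_2$ by fair coin tosses. Lemma \ref{dim} with $S\subset T_2$ gives
$$\tfrac12\theta n\,\P(d\le e^{-\lambda})\le2\E\#\{i:s_i(Y_{T_1^c})\le e^{1-\lambda}\}.$$
The matrix $Y_{T_1^c}$ has the law of a square matrix with $\E\K^2\ll1$ from which an independent random set of rows, of density $\theta/2$, has been deleted. Apply Lemma \ref{del} and integrate over $\lambda\ge L$ to get the first bound. For the second, use
\begin{equation}\label{reg}
\tfrac12\log(1+e^{-2L}/s^2)\le e^{-L}+\big(\log(1/s)-L/2\big)_+ ,
\end{equation}
apply Lemma \ref{del} to $Y_\nu$, and integrate over $\lambda\ge L/2$.

(iii) Let $p(\lambda):=\P(d\le e^{-\lambda},\ q_\beta\le e^{-\lambda})$. Lemma \ref{dim} gives $\theta np(\lambda)\le2\E k_{\lambda-1,\beta}$. Now keep the test row and instead fill in the other absent rows as bare rows. Again $\E\K^2\ll1$, and Lemma \ref{dim} with $S=\{t\}$ gives $p(\lambda)\le\E k_{\lambda-1,\beta}$ for this matrix. By Theorem \ref{uc},
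$$\theta^+\int_Dp(\lambda)\,dz\ll\beta^{1/3}/\lambda+e^{-\lambda}\qquad(\lambda\ge4).$$
The quantity to be bounded is at most $\int_0^L\int_Dp(\lambda)\,dz\,d\lambda$. Use $p\le1$ for $\lambda\le\beta/\theta^+$, and note that $\beta/\theta^+\ge1/\beta\ge4$. The total is $O\big((\beta+\beta^{1/3}\log(1/\beta))/\theta^+\big)$.
\end{proof}

\section{Small ball probabilities}\label{s5}

We now show that noise tends to move a row away from the others when the kernel is spread. Write the entries of $w\sim\m$ as $w_j=y_j+\omega_j\xi_j$. Here $(y_j,\xi_j)$ are iid copies of $(\frac{x+x'}2,\frac{x-x'}2)$, and the $\omega_j$ are independent random signs. Thus $n\E\min(1,|\xi_j|^2)\ge\kappa/4$.

We use two cases of the Paley--Zygmund inequality. For vectors $v_j$ in a Hilbert space,
\begin{equation}\label{pz1}
\P\Big(\big\|\sum\omega_jv_j\big\|^2\ge\tfrac12\sum\|v_j\|^2\Big)\ge\tfrac1{12}.
\end{equation}
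For a sum $\Sigma$ of independent $[0,1]$-valued variables with $\E\Sigma=m$,
\begin{equation}\label{pz2}
\P(\Sigma\ge m/2)\ge m/(4+4m).
\end{equation}
In the next two lemmas, $V$ is any subspace, $c$ is any row vector, and $0<\beta\le1$. Let $B$ be a set of $\lceil\beta n\rceil$ indices with $\|e_j\|_V\ge q_\beta$.

\begin{lemma}[Ordinary rows]\label{hit}
If $w\sim\m$, then with probability $\gg\beta$ we have $\|c+w\|_V\ge\frac14\sqrt{\kappa\beta}\,q_\beta$.
\end{lemma}

\begin{proof}
By \eqref{pz2}, $\sum_{j\in B}|\xi_j|^2\ge\kappa\beta/8$ with probability $\gg\beta$. Condition on $y,\xi$ and apply \eqref{pz1}. Finally, at least one of $\|c+y\pm v\|_V$ is at least $\|v\|_V$.
\end{proof}

\begin{lemma}[Rich rows]\label{rich}
For $K\ge1$ put $\delta:=\sqrt{\kappa/(16K)}$. There is $p_K\in(0,1]$, depending only on $K$ and $\kappa$, such that for large $n$ there is a probability measure $\m_K\le\m/p_K$ satisfying
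$$\P_{w\sim\m_K}\big(\|c+w\|_V<\delta q_\beta\big)\ll(\beta K)^{-1/2}$$
for all $V,c,\beta$.
\end{lemma}

\begin{proof}
Let $\alpha_j:=\min(1,|\xi_j|^2/\delta^2)$, and let $\m_K$ be the law of $w$ conditioned on $\sum_j\alpha_j\ge K$. If $\E\sum\alpha_j\ge2K$, this event has probability at least $1/6$ by \eqref{pz2}. Otherwise $n\E|\xi_1|^2\I(|\xi_1|<\delta)\le\kappa/8$, and so $\P(\alpha_j=1)\ge\kappa/(8n)$. Then the probability is bounded below by the Poisson approximation. This gives $p_K$.

After conditioning, the $\alpha_j$ are still exchangeable. By Chebyshev's inequality for sampling without replacement, $\sum_{j\in B}\alpha_j\ge\beta K/2$ outside an event of probability $O(1/(\beta K))$. Fix such $y,\xi$. We can then choose $\lfloor\beta K/6\rfloor$ disjoint blocks in $B$, on each of which $\sum\alpha_j\ge2$. The block sums $\sum\omega_j\xi_je_j$ are independent and symmetric. By \eqref{pz1}, each has $V$-norm at least $\delta q_\beta$ with probability at least $1/12$. Hence $\gg\beta K$ of them do, outside an event of probability $O(1/(\beta K))$.

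We finish with Kleitman's theorem \cite{Kl}: a random signed sum of $m$ vectors of norm at least $1$ lies in a given open unit ball with probability $O(m^{-1/2})$.
\end{proof}

\begin{corollary}[Inserting rich rows]\label{insert}
Let $\beta\le1/4$ and $K:=\beta^{-21}$. Let $\nu$ be a state with $\theta^+\le\min(\beta^2,p_K)$, and let $0<L\le\beta^{-9}/\theta^+$. If $\nu+h\m_K$ is a state, where $0\le h\le\theta$, then
$$\Psi_{e^{-L}}(\nu+h\m_K)\ge\Psi_{e^{-L}}(\nu)-O\Big(\beta^{1/4}\log\frac{\theta^+}{\theta^+-h}\Big).$$
\end{corollary}

\begin{proof}
For the test law $\m_K$, Lemmas \ref{rich} and \ref{test}(iii) give
$$\EE\ell_L(d)\ll\beta^{1/4}/\theta^++\log(1/\delta)+L(\beta K)^{-1/2}\ll\beta^{1/4}/\theta^+ .$$
The hypotheses persist as $\theta$ decreases, so we may integrate \eqref{der}.
\end{proof}

\section{The drift inequality}\label{s6}

Corollary \ref{insert} loses a small amount at each dyadic scale of $\theta$, and there are about $\log n$ scales. To obtain a summable loss, we trade bare rows for noisy ones while $\theta$ decreases. For $\theta\le\rho\le1$ put
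$$\nu_{\rho,\theta}:=(1-\rho)\m+(\rho-\theta)\delta_0,\qquad\phi(\rho,\theta):=\Psi_0(\nu_{\rho,\theta}).$$
Let $d$ and $d^0$ be the distances for the test laws $\m$ and $\delta_0$, using the same $t$ and $V$. By \eqref{der},
\begin{equation}\label{partials}
\partial_\theta\phi=-\EE\log d^0,\qquad\partial_\rho\phi=\EE\log d^0-\EE\log d .
\end{equation}

Discrete noise may cancel the bare row and make $d$ much smaller than $d^0$. However, two rows cancelled by the same noise vector are nearly equal on $V$. Inserting one of them then kills the other, and this cannot happen often. The argument is a version of the pinning lemma \cite{Mo}.

\begin{lemma}[Cancellation is rare]\label{cancel}
Let $1/n\le\theta\le1/4$, $2\theta\le\rho\le1$ and $L>0$. For every $z$,
$$\int_1^2\E\big(\ell_L(d)-\ell_L(d^0)\big)_+\,du\ll1+L(\theta n)^{-1/3},$$
where the expectation is taken in the state $\nu_{\rho,u\theta}$.
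\end{lemma}

\begin{proof}
Let $T$ consist of $t$ and the absent indices. Given $T$ and the present rows, $t$ is uniform in $T$, and $V$ does not depend on $t$. Write $c_i:=M_i-ze_i$ and $\ell(c):=\ell_L(\|c\|_V)$. For $t'\in T\setminus\{t\}$, let $J_{t'}\in[0,L]$ be the increase in $\ell(c_t)$ caused by inserting the bare row $t'$. Put $J:=\sum_{t'}J_{t'}$. Increasing $u$ turns bare rows into absent ones, so
$$\frac d{du}\E\ell(c_t)=-\frac1u\E J,\qquad\text{whence}\qquad\int_1^2\E J\,du\le2L .$$

Let $\lambda:=L(\theta n)^{-1/3}$, let $w\sim\m$ be independent of everything else, and let $E_i$ be the event $\ell(c_i+w)\ge\ell(c_i)+\lambda+1$. Choose $t'$ uniformly in $T$, independently of $t$. Conditioning on $T$, the present rows and $w$, we get $\P(E_t)^2\le\P(E_t\cap E_{t'})$ from Cauchy--Schwarz.

Suppose that $E_t\cap E_{t'}$ holds, with $t\ne t'$ and $\ell(c_t)\le\ell(c_{t'})$. Then $\ell(c_t)+\lambda\le L$ and $\|c_t-c_{t'}\|_V\le e^{-\ell(c_t)-\lambda}$. Consequently $J_{t'}\ge\lambda$. By the symmetry between $t$ and $t'$,
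$$\P(E_t)^2\le\E\frac1{\#T}+\frac2\lambda\E\frac J{\#T}\ll\frac1{\theta n}+\frac{\E J+L}{\lambda\theta n}.$$
Here we used $J\le L\,\#T$ and $\P(\#T<\theta n/2)\ll1/(\theta n)$. It follows that $\int_1^2\P(E_t)\,du\ll(\theta n)^{-1/3}$. The integrand in the lemma is at most $\lambda+1+L\P(E_t)$, and we are done.
\end{proof}

\begin{theorem}[Drift inequality]\label{drift}
There is a constant $C_1\ge2$ with the following property. If $\beta\le1/4$, $\min(\theta n,1/\theta)\ge\beta^{-30}$ and $2\theta\le\rho\le1$, then
$$\int_1^2\Big(\frac{C_1}\beta\,\partial_\rho\phi+u\,\partial_\theta\phi\Big)(\rho,u\theta)\,du\le O\Big(\frac{\beta^{1/4}}\theta\Big).$$
\end{theorem}

\begin{proof}
Put $L:=\beta^{-8}/\theta$ and $\ell:=\ell_L$. In the state $\nu_{\rho,u\theta}$ define
$$\mathrm{Gain}:=\EE\big(\ell(d^0)-\ell(d)\big)_+,\qquad\mathrm{Loss}:=\EE\big(\ell(d)-\ell(d^0)\big)_+ .$$
Given $V$ and $t$, Lemma \ref{hit} shows that $\ell(d)\le\log(1/q_\beta)+O(\log(1/\beta))$ with probability $\gg\beta$. Hence
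$$\EE\ell(d^0)\le\EE\min\big(\ell(d^0),\log(1/q_\beta)\big)+O(\log(1/\beta))+O(\mathrm{Gain}/\beta).$$
By Lemma \ref{test}(iii) we can fix $C_1\ge2$ such that, with $\Gamma:=C_1/\beta$,
\begin{equation}\label{gain}
2\EE\ell(d^0)\le\Gamma\cdot\mathrm{Gain}+O(\beta^{1/4}/\theta).
\end{equation}

Lemma \ref{test}(ii) gives $-\EE\log d\le\EE\ell(d)+O(\beta^2/\theta)$, while $-\EE\log d^0\ge\EE\ell(d^0)-O(1)$. By \eqref{partials} and \eqref{gain},
\begin{align*}
\Gamma\partial_\rho\phi+u\partial_\theta\phi&=-\Gamma\EE\log d+(\Gamma-u)\EE\log d^0\\
&\le\Gamma(\mathrm{Loss}-\mathrm{Gain})+2\EE\ell(d^0)+O(\beta/\theta)\\
&\le\Gamma\cdot\mathrm{Loss}+O(\beta^{1/4}/\theta).
\end{align*}
Finally, Lemma \ref{cancel} gives $\int_1^2\mathrm{Loss}\,du\ll1+L\beta^{10}\ll\beta^2/\theta$.
\end{proof}

\section{Proof of Theorem \ref{ssv}}\label{s7}

Let $\eps$ be small. We apply Corollary \ref{insert} twice, both times with $\beta=\eps^5$, so that $K=\eps^{-105}$. Set
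$$\theta_0:=\eps^{30}p_K,\qquad\theta_1:=\eps^{-30}/n,\qquad\eta:=\exp\big(-1/(\eps\theta_0)\big).$$
We show that $\Psi_0(\m)\ge\Psi_\eta(\m)-O(\eps^{1/4})$ for large $n$. This proves the theorem.

\subsection*{The intermediate scales}
For $\theta_1\le\theta\le\theta_0$ define
$$\beta(\theta):=\eps\min\Big(\frac{\theta_0}\theta,\frac\theta{\theta_1}\Big)^{-1/30},\qquad\rho(\theta):=2\theta_1+\int_{\theta_1}^\theta\frac{C_1}{\beta(s)}\,ds .$$
Then $\rho(\theta)\ge2\theta$ and $\rho_0:=\rho(\theta_0)\ll\theta_0/\eps$. Also $\min(\theta n,1/\theta)\ge\beta(\theta)^{-30}$. Theorem \ref{drift} bounds the derivative of $\int_1^2\phi(\rho(\theta),u\theta)\,du$ from above by $O(\beta(\theta)^{1/4}/\theta)$. This has integral $O(\eps^{1/4})$, so
\begin{equation}\label{middle}
\int_1^2\phi(2\theta_1,u\theta_1)\,du\ge\int_1^2\phi(\rho_0,u\theta_0)\,du-O(\eps^{1/4}).
\end{equation}

\subsection*{The first rows}
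Let $\theta\in[\theta_0,2\theta_0]$ and $h:=\theta_0/\eps^2$. We pass from $\m$ to $\nu_{\rho_0,\theta}$ in three moves, and bound the decrease of $\Psi_\eta$ in each.

First delete rows, to reach the state $(1-\rho_0)\m-h\m_K$. This is a positive measure because $h\le\eps^{28}p_K$. By \eqref{remove} the cost is $O(\eps)$.

Next add $(\rho_0-\theta)\delta_0$. The absent mass stays at least $h$, so by \eqref{der} and Lemma \ref{test}(i) the cost is $O(\rho_0/h)=O(\eps)$.

Finally add $h\m_K$. Here $\theta^+\le3h$ throughout, so Corollary \ref{insert} applies with $L=1/(\eps\theta_0)$. The cost is $O(\eps^{5/4}\log(1/\eps))=O(\eps)$.

Removing the regularization by Lemma \ref{test}(ii), we conclude that
\begin{equation}\label{top}
\phi(\rho_0,\theta)\ge\Psi_\eta(\m)-O(\eps^{1/4}).
\end{equation}

\subsection*{The last rows}
Let $\nu_1:=(1-2\theta_1)\m$ and $\nu_2:=\nu_1+2\theta_1\m_K$, and put $L:=n/\eps$. Deleting the bare rows and using \eqref{remove}, we have
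$$\Psi_{e^{-L}}(\nu_1)\ge\Psi_0(\nu_1)\ge\phi(2\theta_1,u\theta_1)-o(1)\qquad(1\le u\le2).$$
Corollary \ref{insert} gives $\Psi_{e^{-L}}(\nu_2)\ge\Psi_{e^{-L}}(\nu_1)-O(\eps)$. The state $\nu_2$ has no absent rows, so by \eqref{reg} and \eqref{Z},
$$\Psi_{e^{-L}}(\nu_2)-\Psi_0(\nu_2)\ll e^{-L}+\frac{\EE Z^2}{nL}\ll\eps .$$
The density of $\nu_2^{\otimes n}$ with respect to $\m^{\otimes n}$ has variance at most $(1+4\theta_1^2/p_K)^n-1=o(1)$. Also $\int_DU_n$ has bounded second moment, by \eqref{mom} and \eqref{Z}. Hence $\Psi_0(\nu_2)=\Psi_0(\m)+o(1)$, and so
$$\Psi_0(\m)\ge\phi(2\theta_1,u\theta_1)-O(\eps).$$
Together with \eqref{middle} and \eqref{top}, this completes the proof. \qed

\section{Proof of the circular law and the limit law}\label{s8}

\begin{proof}[Proof of Corollary \ref{brown}]
Changing one row changes the distribution function of the singular values by at most $1/n$. By the bounded differences inequality, the singular value distribution of $X-z$ converges to $\sigma_z$ in probability. By \eqref{mom}, for fixed $\eta>0$,
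$$\E\|U_{n,\eta}-U_\eta\|_{L^1(D)}\to0,\qquad U_\eta(z):=\tfrac12\int\log(s^2+\eta^2)\,d\sigma_z(s).$$
As $\eta\to0$, the functions $U_\eta$ decrease to $U$. Their integrals are bounded below by \eqref{Z}, so they converge in $L^1(D)$. Theorem \ref{ssv} now gives $\E\|U_n-U\|_{L^1(D)}\to0$.

Taking Laplacians, the ESD converges vaguely to $\mu:=\frac1{2\pi}\Delta U$ in probability. Weyl's inequality gives $\frac1n\sum_k(\log^+|\lambda_k|)^2\le\K^2$. Thus no mass escapes to infinity, and $U$ is the logarithmic potential of $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}]
By \eqref{H}, $a_n=O(n^{-1/2})$ and $n\P(|x|>A)\ll1/\log^2(1+A)$. Put $y:=x-a_n$ and $\Theta(t):=-\log\E e^{-tS}$. The convergence of $S_n$ gives
\begin{equation}\label{levy}
n\big(1-\E e^{-t|y|^2}\big)\to\Theta(t)
\end{equation}
locally uniformly in $t\ge0$. The measures $n(1-e^{-v})\P(|y|^2\in dv)$ therefore have Laplace transforms tending to $\Theta(t+1)-\Theta(t)$, and so converge vaguely. For all $A\ge2$ outside a countable set, it follows that
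$$c_k:=\lim n\E|y|^{2k}\I(|y|\le A)\qquad(k\ge1)$$
exists and depends only on $A$ and the law of $S$.

Replace each entry by $y\I(|y|\le A)$ minus its mean, which is $O_A(1/n)$. This changes $N_n$ by a matrix of expected rank $O(1+n/\log^2A)$. Expand the expected normalized trace of a word of length at most $2k$, in the new matrix and its adjoint, as a sum over closed walks. Walks of a given shape, with $v$ vertices and $e$ distinct entries, contribute $O_{A,k}(n^{v-1-e})$. So only trees survive in the limit. A closed walk on a tree uses each entry as often as its conjugate. Hence the limit is a polynomial in the $c_j$, of size at most $O_A(k)^{2k}$.

By Carleman's criterion, the expected singular value distribution of each shift of the truncated matrix converges. Letting $A\to\infty$ and using the rank bound, we get the same for $N_n-z$. The limit $\sigma_z$ depends only on $z$ and the law of $S$.

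If $S\equiv0$ then $\sigma_0=\delta_0$. Weyl's inequality $\sum\log^+(|\lambda_k|/r)\le\sum\log^+(s_k/r)$ for $r>0$, together with \eqref{mom}, gives $\mu_n\to\delta_0$.

Otherwise we claim that \eqref{hyp} holds with $M=0$ and some $\kappa>0$. If not, then along a subsequence there are constants $\gamma_n$ with $n\E\min(1,|x-\gamma_n|^2)\to0$. Since $x\to0$ in probability, $\gamma_n\to0$. It follows that $a_n-\gamma_n=o(n^{-1/2})$ and $S_n\to0$ in probability, a contradiction. So Corollary \ref{brown} applies. The limit is rotation invariant, because multiplying $x$ by a constant phase does not change $S$.
\end{proof}

Complex Gaussian entries of variance $1/n$ have $S\equiv1$, and they obey the circular law \cite{Me}. Hence $\mu_S=\mu_\infty$ when $S\equiv1$. This proves the sufficiency in Theorem \ref{crit}.

\section{Necessity of the condition}\label{s9}

Since $S_n$ is tight, and Theorem \ref{limit} holds along subsequences, it suffices to show that $\mu_S=\mu_\infty$ forces $S\equiv1$. So assume that $\mu_S=\mu_\infty$. Then $S\not\equiv0$, and for almost every $z$,
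$$U(z)=\tfrac12(|z|^2-1)\quad(|z|\le1),\qquad U(z)=\log|z|\quad(|z|\ge1).$$
We may replace $x$ by $x-a_n$ times an independent uniform phase, since this preserves \eqref{H} and $S$. Then $a_n=0$, and $U$ and $\E U_{n,\eta}$ are radial. The value of $U$ near the origin will show that $S$ is not too small, and its value outside the disk that $S$ is not too large.

\begin{lemma}\label{low}
We have $\E\log S\ge0$.
\end{lemma}

\begin{proof}
Condition on the squared row lengths $S^{(1)},\dots,S^{(n)}$. The entries of row $i$ remain centered and uncorrelated, with variance $S^{(i)}/n$. The second moment of the determinant is therefore a permanent (compare \cite{HS}):
$$\E|\det(N_n-z)|^2=\sum_{B\subset[n]}|z|^{2(n-\#B)}\frac{(\#B)!}{n^{\#B}}\prod_{i\in B}S^{(i)}\le e\sqrt n\prod_i\Big(|z|^2+\frac{S^{(i)}}e\Big).$$
By Jensen's inequality and \eqref{mom}, $|z|^2-1\le\E\log(|z|^2+S/e)$ for almost every $|z|<1$. Now let $z\to0$.
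\end{proof}

In particular $S>0$ almost surely, so $\Theta(\infty)=\infty$.

\begin{lemma}\label{up}
We have $\E S^s\le1$ for some $s>0$.
\end{lemma}

The proof uses the resolvent recursion, as in \cite{BCC}. It leads to an inequality for the smoothing transform \cite{DL}.

\begin{proof}
Choose $1<r'<r<2$ with $U(r)=\log r$ and $U(r')=\log r'$. Fix $\eta>0$, and put
$$Y:=N_n-r,\qquad H:=\begin{pmatrix}\eta&Y\\-Y^*&\eta\end{pmatrix}.$$
Then $\det H=\det(Y^*Y+\eta^2)$ and $\|H^{-1}\|\le1/\eta$. The lower right block of $H^{-1}$ is $\eta(Y^*Y+\eta^2)^{-1}$; call its diagonal entries $h_j$.

Remove the first row and column of $Y$, and let $u$ and $v$ be their off-diagonal parts. Let $(G_{ab})$ be the blocks of the inverse of the reduced matrix $H$. The Schur complement is
$$\begin{pmatrix}\eta+P&\gamma-r\\r-\bar\gamma&\eta+P'\end{pmatrix},\qquad P:=uG_{22}u^*,\quad P':=v^*G_{11}v,\quad\gamma:=x_{11}-uG_{21}v .$$
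Let $Q:=(\eta+P)(\eta+P')+|r-\gamma|^2$ be its determinant. By exchangeability,
\begin{equation}\label{cav}
h_1=\frac{\eta+P}Q,\qquad\partial_r\E U_{n,\eta}(r)=\E\frac{\operatorname{Re}(r-\gamma)}Q .
\end{equation}

Truncate $u$ and $v$ at a large constant $A$. Because of the random phases, $uG_{21}v$ and the off-diagonal part of $P$ then have variance $O_{A,\eta}(1/n)$. So $\gamma\to0$ and $P-\sum_j|u_j|^2(G_{22})_{jj}\to0$ in probability.

Pass to a subsequence along which the tight sequence $(h_1,P,Q)$ converges in law to a limit $(h,P,Q)$. Then $h>0$, $Q\ge r^2$ and $Qh\ge P$. Resampling or removing a row or column of $Y$ changes $H^{-1}$ by $O(1/\eta)$ in trace norm. By the Efron--Stein inequality, the empirical distribution of the $(G_{22})_{jj}$ converges in probability to the law of $h$. These entries are independent of $u$, so \eqref{levy} gives
$$\E e^{-tQh}\le\E e^{-tP}=\exp\big(-\E\Theta(th)\big)\qquad(t>0).$$

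The function $\E U_{n,\eta}$ is radial and subharmonic, hence convex in $\log r$. By \eqref{cav},
$$\E\frac{r^2}Q\ge\frac{U_\eta(r)-U_\eta(r')}{\log(r/r')}.$$
The right side tends to $1$ as $\eta\to0$, so $Q\to r^2$ in probability. Divide $h$ by a median, and take a subsequential limit in law on $[0,\infty]$ as $\eta\to0$. This gives $h_*$ with $\P(h_*\le1)\ge\frac12$ and $\P(h_*\ge1)\ge\frac12$. By Fatou's lemma,
\begin{equation}\label{smooth}
\E e^{-tr^2h_*}\le\exp\big(-\E\Theta(th_*)\big)\qquad(t>0).
\end{equation}
The left side is positive and $\Theta(\infty)=\infty$, so $h_*<\infty$ almost surely.

Choose $\tau\in(0,1)$ with $\Theta(1/\tau)\ge4$. By concavity, $\Theta(t)\ge4(1-e^{-\tau t})$. For $g(t):=1-\E e^{-th_*}$, the bound \eqref{smooth} gives $4g(\tau t)\le-\log(1-g(4t))\le2g(4t)$ when $t$ is small. Hence $g(t)=O(t^{2s})$ as $t\to0$, where $2s:=\log2/\log(4/\tau)$. Note that $s$ does not depend on $r$. Since $\E h_*^s$ is a constant multiple of $\int_0^\infty g(t)t^{-1-s}dt$, we have $0<\E h_*^s<\infty$.

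By Jensen's inequality, the right side of \eqref{smooth} is at most $\E e^{-tSh_*}$, with $S$ independent of $h_*$. The same integral formula now gives $r^{2s}\E h_*^s\ge\E S^s\,\E h_*^s$. Cancel $\E h_*^s$ and let $r\to1$.
\end{proof}

The variable $S^s-1-s\log S$ is non-negative, and vanishes only when $S=1$. By Lemmas \ref{low} and \ref{up} its mean is at most $0$. Hence $S\equiv1$, and Theorem \ref{crit} is proved. \qed

\section{Almost sure convergence}\label{s10}

We now prove Theorem \ref{strong}. Put $X:=N_n$ and $p:=\frac12\P(|x-x'|\ge n^{-C})$. Then
\begin{equation}\label{anti}
\sup_{a\in\C}\P\big(|x-a|<\tfrac12n^{-C}\big)\le1-p,
\end{equation}
and $\|X\|\le n^{C+1}$ with probability $1-O(n^{-2})$. The idea is that near-null vectors at different values of $z$ are linearly independent. Together they impose many constraints on a row, and Odlyzko's argument \cite{Od} applies.

Fix a closed disk $\Omega$. Let $F_b$ be the largest volume spanned by $n-b$ rows of $X-z$, the maximum being also over $z\in\Omega$.

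\begin{lemma}\label{last}
Let $b_0:=\lceil n^{3/4}\rceil$. With probability $1-O(n^{-2})$ we have $F_0\ge e^{-o(n)}F_{b_0}$.
\end{lemma}

\begin{proof}
For $1\le b\le b_0$ put $m:=\lceil10\log n/(pb)\rceil\le n$ and $\lambda:=C'm\log n$, where $C'$ is a large constant. The sum of $\lambda$ over $b$ is $O(b_0\log n+p^{-1}\log^3n)=o(n)$. It therefore suffices to show that the event
$$\|X\|\le n^{C+1},\qquad F_{b-1}\le e^{-\lambda}F_b$$
has probability $O(n^{-3})$.

Suppose that it holds, and let $F_b$ be attained at $z_0$ by the rows outside $T$. Their wedge product is a polynomial in $z$ of degree at most $n$. By Bernstein's inequality, its norm is at least $F_b/2$ at all points of $\Omega$ within $c/n$ of $z_0$. Choose among these points $m$ horizontally consecutive points $z_1,\dots,z_m$ of a fixed grid of mesh $n^{-3}$. Let $B_i$ be an $n\times b$ matrix with orthonormal columns in $V_T(z_i)$, chosen as a function of the rows outside $T$. Then
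\begin{equation}\label{near}
|(X_t-z_ie_t)B_i|\le2e^{-\lambda}\qquad(t\in T,\ 1\le i\le m).
\end{equation}

Let $P_1,\dots,P_m$ be the Lagrange polynomials for the nodes $z_i$. We have $\|P_i(X)\|\le n^{O(m)}$. Dividing $P_i-P_i(z_k)$ by $z-z_k$ and using \eqref{near}, we also have
$$\|P_i(X)B_k-\I(i=k)B_k\|\le n^{O(m)}e^{-\lambda}.$$
For large $C'$, it follows that $B:=(B_1,\dots,B_m)$ satisfies $|Ba|\ge n^{-O(m)}|a|$ for all $a$. The implied constant does not depend on $C'$. Choose a set $J$ of $mb$ rows of $B$ maximizing $|\det B_J|$. By Cramer's rule, $\|B_J^{-1}\|\le n^{O(m)}$.

Now fix $T$ and the $z_i$, for which there are $O(n^{b+6})$ choices. Condition on the rows outside $T$. They determine $B$ and $J$, and we may assume that the last bound holds. Condition also on the $x_{tj}$ with $t\in T$ and $j\notin J$. Then \eqref{near} confines each of the remaining $mb^2$ entries to a fixed disk of radius $n^{O(m)}e^{-\lambda}<\frac12n^{-C}$. By \eqref{anti}, this has probability at most $(1-p)^{mb^2}\le n^{-10b}$. The union bound finishes the proof.
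\end{proof}

\begin{proof}[Proof of Theorem \ref{strong}]
Let $H_n(z)$ be the average of $\log s_i(X-z)$ after each singular value is clipped to the interval $[e^{-n^{1/3}},n^{C+2}]$. For $z\in D$, fixed $\eta>0$ and large $n$, we have $U_n\le H_n\le U_{n,\eta}$ whenever $\|X\|\le n^{C+1}$. So $\E\|H_n-U\|_{L^1(D)}\to0$, by Theorem \ref{ssv} and Corollary \ref{brown}. Changing one row changes $H_n$ by $O(n^{-2/3})$. By bounded differences and Borel--Cantelli, $H_n\to U$ in $L^1_{\rm loc}$ almost surely.

Almost surely, for large $n$, we also have $\|X\|\le n^{C+1}$, and Lemma \ref{last} holds for each disk $\Omega$ with rational center and radius. Fix such an outcome. By \eqref{Z}, for all $z\in\Omega$ outside a set of measure $o(1)$, at most $b_0$ singular values of $X-z$ are below $e^{-n^{1/3}}$. For such $z$, the Cauchy--Binet formula gives
$$\log F_{b_0}\ge\sum_{i\le n-b_0}\log s_i(X-z)-b_0\log n\ge nH_n(z)-o(n),$$
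where the singular values are in decreasing order. By Lemma \ref{last},
\begin{equation}\label{sup}
\liminf_{n\to\infty}\max_\Omega U_n\ge\operatorname*{ess\,sup}_\Omega U .
\end{equation}

The functions $U_n$ are subharmonic. They are locally bounded above, since $U_n\le H_n$, and they do not tend to $-\infty$. By the compactness theorem and Hartogs' lemma \cite[Theorem 4.1.9]{Ho}, every subsequence has a further subsequence converging in $L^1_{\rm loc}$ to a subharmonic function $u$, and along it $\limsup\max_\Omega U_n\le\max_\Omega u$. From $U_n\le H_n$ we get $u\le U$ almost everywhere. Shrinking $\Omega$ to a Lebesgue point of $U$ in \eqref{sup}, and using upper semicontinuity, we get $u\ge U$ almost everywhere. Hence $U_n\to U$ in $L^1_{\rm loc}$. Taking Laplacians gives $\mu_n\to\mu_S$.
\end{proof}

\end{document}
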